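\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\title[Stable surfaces in hyperk\"ahler $4$-manifolds]{Stable surfaces of nonnegative self-intersection in a K3 surface are holomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed, connected, oriented, stable minimal surface immersed in a hyperk\"ahler $4$-manifold is holomorphic if its normal Euler number is at least $-2$, apart from one exceptional case in genus two, which occurs in flat tori. The threshold $-2$ is optimal. The theorem comes from a sharp lower bound for the Morse index of non-holomorphic minimal surfaces, whose counterpart in $\R^4$ bounds the density at infinity by the index.
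\end{abstract}
\maketitle

A hyperk\"ahler $4$-manifold, such as $\R^4$, a flat torus, or a Ricci-flat K3 surface, is K\"ahler for a whole $2$-sphere of complex structures, and a curve which is holomorphic for any one of them minimizes area. In the flat case Micallef \cite{micallef} proved a converse: oriented stable minimal surfaces which are closed in a $4$-torus, or complete and parabolic in $\R^4$, are holomorphic for an orthogonal complex structure. Edelen, Franco Reyna and Minter \cite{efm} recently deduced that such surfaces in $\R^4$ are algebraic when they have quadratic area growth, with degree equal to the density at infinity.

For curved hyperk\"ahler metrics the converse is false. Micallef and Wolfson \cite{mw93} found a strictly stable, non-holomorphic sphere with normal Euler number $e=-4$ in the double cover of the Atiyah--Hitchin manifold, and Foscolo \cite{foscolo} constructed such spheres in K3 surfaces (see also \cite{mw06}). In the positive direction, \cite{mw93} shows that a closed oriented stable surface is holomorphic if its normal bundle has a nonzero holomorphic section. Riemann--Roch provides such a section when $e$ is at least the genus. This leaves a gap that widens with the genus, and to our knowledge it has been open whether any lower bound on $e$ alone forces holomorphicity. The recent holomorphicity theorems in \cite{fraser-schoen, ckm, sagman-thalmaier, li-wang} rest on other hypotheses, such as covering stability, low genus, or reduced normal holonomy.

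Here we find the exact threshold. The argument of \cite{micallef}, which drives \cite{efm}, sums the second variation over test fields built from a parallel frame. The potential terms cancel in the sum, so stability forces each test field to be a Jacobi field. A K3 surface has no parallel frame, but it has three parallel complex structures $I_1,I_2,I_3$, and we use the frames $X, I_1X, I_2X, I_3X$ generated by a vector field $X$ defined only along the surface. The sum of the four second variations turns out to be the squared norm of a Cauchy--Riemann operator applied to $X$. This operator has real index $2e$, whatever the genus. On a non-holomorphic surface the first variation formula gives it an eight-dimensional space of cokernel elements, so it has a kernel as soon as $e\geq -2$.

Several ingredients have earlier sources. Averaging the second variation goes back to Lawson--Simons \cite{lawson-simons}, and the sum over $I_1,I_2,I_3$ was used for closed geodesics by Bourguignon--Yau \cite{bourguignon-yau}. Our operator is a form of the Dirac operator of a submanifold, cf.~\cite{bar}. The count of linear conditions which turns its kernel into a Morse index bound is modelled on Ros \cite{ros}, and Taubes \cite{taubes} proved an analogous index bound for Yang--Mills connections.

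\vspace{3mm}

Throughout, $M$ is a hyperk\"ahler $4$-manifold, not necessarily complete, with the orientation given by its complex structures. We call an oriented surface in $M$ \emph{holomorphic} if it is holomorphic for $y_1I_1+y_2I_2+y_3I_3$, for some constant unit vector $y\in\R^3$. Given a possibly branched minimal immersion $F:\Sigma\to M$ of a closed connected surface, write $e$ for the Euler number of its normal bundle and $b$ for its total branching order. If $\Sigma$ is non-orientable, $e$ means half of the corresponding number on the oriented double cover. For an oriented embedded surface, $e$ is the self-intersection number $[\Sigma]\cdot[\Sigma]$.

Write $\Ind(F)$ for the Morse index of area, so that $F$ is stable when $\Ind(F)=0$. Set $p(F)=1$ if $F^*TM$ has trivial holonomy, and $p(F)=0$ otherwise.

We begin with the statement for stable surfaces.

\begin{theorem}\label{thm:stable}
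Let $F:\Sigma\to M$ be a stable minimal immersion of a closed, connected, oriented surface into a hyperk\"ahler $4$-manifold, and suppose that $e\geq -2$. Then one of the following holds:
\begin{enumerate}
\item[\textnormal{(i)}] $F$ is holomorphic;
\item[\textnormal{(ii)}] $e=-2$, $\Sigma$ has genus two, $F^*TM$ has trivial holonomy, and $F$ is not strictly stable.
\end{enumerate}
\end{theorem}

\begin{remark}
An immersed holomorphic curve of genus $g$ is stable and has $e=2g-2\geq -2$. So outside of case (ii), stability together with $e\geq -2$ characterizes immersed holomorphic curves. The number $e$ is always even, and the spheres of \cite{mw93, foscolo} show that $-2$ cannot be lowered to $-4$, even in a K3 surface. We do not know whether a lower threshold holds when the genus is fixed and large.
\end{remark}

\begin{remark}
Case (ii) does occur. Embed a genus two curve in its Jacobian with a flat K\"ahler metric, and give the torus the hyperk\"ahler structure of the opposite orientation. We have not been able to exclude (ii) in a K3 surface, where it would require the curvature tensor $R(v,w)$ of $M$ to vanish for all $v,w$ tangent to $\Sigma$.
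\end{remark}

\begin{remark}
The tangent planes of an oriented minimal immersion define a conformal Gauss map $\gamma$ to the sphere of complex structures. Its degree $d\geq 0$ satisfies $e=2g-2-2d$, see \cite{webster, mw93}. Theorem \ref{thm:stable} therefore says that, outside of (ii), a stable surface has $d=0$ or $d\geq g+1$. For $g\leq 1$ this holds without stability, so the content of the theorem lies in higher genus.
\end{remark}

Behind Theorem \ref{thm:stable} is an index estimate, which also allows branch points and non-orientable surfaces.

\begin{theorem}\label{thm:index}
Let $F:\Sigma\to M$ be a branched minimal immersion of a closed connected surface into a hyperk\"ahler $4$-manifold. If $\Sigma$ is oriented and $F$ is not holomorphic, then
\begin{equation}\label{eqn:index-or}
\Ind(F)\geq \frac{e-b}{2}+2-p(F).
\end{equation}
If $\Sigma$ is non-orientable, then
\begin{equation}\label{eqn:index-nonor}
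\Ind(F)\geq \frac{e-b}{2}+1-p(F).
\end{equation}
\end{theorem}

\begin{remark}
Both bounds are attained. Equality holds in \eqref{eqn:index-or} for the stable sphere of \cite{mw93}, where $e=-4$ and $p=0$. It also holds for the Schwarz P surface in $T^3\times S^1$, where $e=0$, $p=1$, and the index is one by \cite{ross}. Equality holds in \eqref{eqn:index-nonor} for the projective plane in the Atiyah--Hitchin manifold covered by that sphere.
\end{remark}

The method applies to complete surfaces in $\R^4$ after compactifying them. As in \cite{efm}, the density at infinity then appears as a degree, and we obtain a quantitative form of Micallef's theorem.

\begin{theorem}\label{thm:R4}
Let $F:\Sigma\to\R^4$ be a complete, connected, oriented minimal immersion of finite total curvature, with $r$ ends and density $\Theta$ at infinity. Let $e$ be the Euler number of its normal bundle extended across the ends. If $F$ is not holomorphic for any orthogonal complex structure on $\R^4$, then
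\begin{equation}\label{eqn:R4}
\Theta+r+|e|\leq 2\,\Ind(F)+2.
\end{equation}
\end{theorem}

\begin{remark}
The catenoid and Enneper's surface, viewed in $\R^4$, give equality. No such bound holds for algebraic curves, which are stable and have arbitrary density. For surfaces in $\R^3$ a stronger estimate, which also controls the genus, is due to Chodosh--Maximo \cite{chodosh-maximo}. Our argument does not bound the genus.
\end{remark}

In a K3 surface, Theorem \ref{thm:stable} describes all embedded stable surfaces in classes of nonnegative square.

\begin{cor}\label{cor:K3}
Let $M$ be a K3 surface with a Ricci-flat K\"ahler metric, and let $\beta\in H_2(M,\Z)$ satisfy $\beta\cdot\beta\geq 0$. Consider the closed, connected, oriented, embedded, stable minimal surfaces in the class $\beta$.
\begin{enumerate}
\item[\textnormal{(i)}] Each of them is area-minimizing and has genus $1+\frac12\beta\cdot\beta$. If $\beta=0$ there are none.
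\item[\textnormal{(ii)}] They are all holomorphic for the same complex structure, and lie in a single linear system. If $\beta\cdot\beta>0$ they are algebraic curves in a projective surface.
\end{enumerate}
\end{cor}

\section{Proof of the Main Results}

Put $I_0=\mathrm{Id}$, and order the complex structures so that $I_1I_2=I_3$. They define a parallel left action of the quaternions $\HH$ on $TM$, with $|qv|=|q||v|$. For each unit vector $v$, the vectors $I_0v,\dotsc,I_3v$ form an orthonormal basis, and hence
\begin{equation}\label{eqn:frame}
\sum_{\alpha=0}^3\ip{I_\alpha Y}{v}\ip{I_\alpha Y'}{v}=\ip{Y}{Y'}\qquad\text{for all } Y,Y'.
\end{equation}
Our curvature convention is $R(v,w)=[\nabla_v,\nabla_w]-\nabla_{[v,w]}$. The operators $R(v,w)$ commute with $\HH$, and the Ricci tensor vanishes.

We treat closed and complete surfaces together. Let $(S,j)$ be a closed connected Riemann surface, let $S^\circ$ be the complement of a finite set, and let $F:S^\circ\to M$ be a conformal minimal immersion of one of two types:
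\begin{enumerate}
\item[(A)] $F$ extends to a branched minimal immersion of $S$;
\item[(B)] $M=\R^4$, and $F$ is complete with finite total curvature.
\end{enumerate}
Every surface in Theorem \ref{thm:R4} is of type (B), by the following classical result.

\begin{theorem}[Structure of the ends, \cite{chern-osserman, jorge-meeks}]\label{thm:ends}
A complete, connected, oriented minimal surface $F$ of finite total curvature in $\R^n$ is conformally a closed Riemann surface with $r<\infty$ punctures. The form $\partial F$ is meromorphic, with a pole of order $m_i+1\geq 2$ at the $i$-th puncture, and $\Theta=m_1+\dots+m_r$.
\end{theorem}

Let $E$ be the bundle $F^*TM$ over $S$ in case (A), and the trivial bundle $S\times\R^4$ in case (B). Over $S^\circ$ it splits as $E=T\oplus N$ into tangent and normal bundles. In a complex coordinate $z$, the derivative $F_z$ is a holomorphic section of $E\otimes\C$ for the operator $\nabla_{\bar z}$. Near a point of $S\setminus S^\circ$ it therefore equals $z^m$ times a smooth nowhere zero isotropic section, whose real and imaginary parts span $T$.It follows that $T$ and $N$ extend smoothly over $S$. Summing the orders $m$, we get
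\begin{equation}\label{eqn:degT}
\deg T=\chi(S)+b,
\end{equation}
where $b$ is the total branching order in case (A), and we define $b=-(\Theta+r)$ in case (B).

Below, $e_1,e_2$ is an oriented orthonormal frame of $T$ over part of $S^\circ$, and $\nabla_i=\nabla_{e_i}$. We write $A(v,w)=(\nabla_vw)^\perp$ for the second fundamental form, and $A_{ik}=A(e_i,e_k)$. For a section $X$ of $E$ set
\[
\Div X=\sum_i\ip{\nabla_iX}{e_i},\qquad \cR X=\sum_iR(X,e_i)e_i.
\]

Let $Q$ be the second variation of area on sections of $N$, and let $L$ be the Jacobi operator, so that $Q(s)=\int\ip{Ls}{s}$. We need the second variation for fields which are not normal. If $X$ is compactly supported in $S^\circ$, the metric induced by $\exp_F(tX)$ is
\[
\delta_{ik}+t\big(\ip{\nabla_iX}{e_k}+\ip{\nabla_kX}{e_i}\big)+t^2\big(\ip{\nabla_iX}{\nabla_kX}-\ip{R(e_i,X)X}{e_k}\big)+O(t^3).
\]
Since $F$ is critical for area, and area is invariant under reparametrization, the Hessian of area depends only on $X^\perp$. Expanding the area element thus gives the standard formula
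\begin{equation}\label{eqn:second-var}
\begin{aligned}
Q(X^\perp)=\int\Big(&\sum_i|(\nabla_iX)^\perp|^2+(\Div X)^2\\
&-\sum_{i,k}\ip{\nabla_iX}{e_k}\ip{\nabla_kX}{e_i}-\ip{\cR X}{X}\Big).
\end{aligned}
\end{equation}

For a normal section $s$ and a conformal coordinate $x_1+\sqrt{-1}x_2$, the integrand of $Q(s)$ is
\[
\sum_i\Big(|(\nabla_{\partial_i}s)^\perp|^2-|(\nabla_{\partial_i}s)^\top|^2-\ip{R(s,F_{x_i})F_{x_i}}{s}\Big)\,dx_1\,dx_2,
\]
with no curvature term in case (B). Its coefficients are smooth on all of $S$. So $Q$ is the quadratic form of a self-adjoint elliptic operator on $S$, with respect to any smooth conformal metric.

By the logarithmic cutoff trick, smooth sections compactly supported in $S^\circ$ are dense in $W^{1,2}(S)$. Hence \eqref{eqn:second-var} holds for every smooth section $X$ over $S$, and $\Ind(F)$ is the number of negative eigenvalues of $Q$ on $S$.

\vspace{3mm}

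The \emph{Gauss map} $\gamma:S\to S^2\subset\mathrm{Im}\,\HH$ is defined by the condition that $\gamma$ acts on $T$ as rotation by $+90^\circ$, that is, $e_2=\gamma e_1$. It is constant exactly when $F$ is holomorphic. Multiplication by $\gamma$ also preserves $N$, and $e$ is the degree of the complex line bundle $(N,\gamma)$.

We will use the other complex structure on $E$ adapted to the splitting:
\[
\cJ=-\gamma\ \text{ on } T,\qquad \cJ=\gamma\ \text{ on } N.
\]
We have $\cJ(qe_1)=-qe_2$ for every $q\in\HH$. For $q=1$ and $q=\gamma$ this is the definition. If $q$ is orthogonal to both, then $qe_1\in N$ and $\gamma qe_1=-q\gamma e_1=-qe_2$. Since $E=\HH e_1$, it follows that $\cJ$ commutes with the action of $\HH$. By \eqref{eqn:degT},
\begin{equation}\label{eqn:degE}
\deg(E,\cJ)=e-\chi(S)-b.
\end{equation}

Define a Cauchy--Riemann operator $D:\Gamma(E)\to\Omega^{0,1}(E,\cJ)$ on $S$ by
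\[
DX=\nabla X+\cJ\circ\nabla X\circ j,\qquad\text{so that}\quad DX(e_1)=\nabla_1X+\cJ\nabla_2X.
\]
It commutes with $\HH$. Using $e_2=-\cJ e_1$ we find
\begin{equation}\label{eqn:div}
\Div(qX)=\ip{q\,DX(e_1)}{e_1}\qquad\text{for all } q\in\HH.
\end{equation}
So $DX=0$ precisely when $X$, $I_1X$, $I_2X$, $I_3X$ are all divergence-free along the surface.

The first lemma is the identity on which everything rests.

\begin{lemma}\label{lem:trace}
For every smooth section $X$ of $E$ over $S$,
\[
\sum_{\alpha=0}^3Q\big((I_\alpha X)^\perp\big)=2\int|\nabla_1X+\cJ\nabla_2X|^2.
\]
\end{lemma}

\begin{proof}
Write $Y_i=\nabla_iX$, so that $\nabla_i(I_\alpha X)=I_\alpha Y_i$. We sum the integrand of \eqref{eqn:second-var} over the four fields $I_\alpha X$.

Applying \eqref{eqn:frame} to two orthonormal normal vectors, the first term contributes $2|Y_1|^2+2|Y_2|^2$. The $I_\alpha X$ are orthogonal and have length $|X|$, so the curvature term contributes $-|X|^2\sum_i\mathrm{Ric}(e_i,e_i)=0$. The two middle terms contribute
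\[
2\sum_\alpha\Big(\ip{I_\alpha Y_1}{e_1}\ip{I_\alpha Y_2}{e_2}-\ip{I_\alpha Y_1}{e_2}\ip{I_\alpha Y_2}{e_1}\Big).
\]
Since $\ip{I_\alpha Y}{e_2}=\ip{I_\alpha\cJ Y}{e_1}$, by \eqref{eqn:frame} this equals
\[
2\ip{Y_1}{\cJ Y_2}-2\ip{\cJ Y_1}{Y_2}=4\ip{Y_1}{\cJ Y_2}.
\]
The total is $2|Y_1+\cJ Y_2|^2$.
\end{proof}

Minimality has two further consequences for $\gamma$ and $\cJ$. The induced connections on $T$ and $N$ commute with $\gamma$, so $\nabla\gamma$ and $\nabla\cJ$ exchange $T$ and $N$. For $v\in T$,
\begin{equation}\label{eqn:nabla}
\begin{aligned}
(\nabla_i\gamma)v&=A(e_i,\gamma v)-\gamma A(e_i,v),\\
(\nabla_i\cJ)v&=-A(e_i,\gamma v)-\gamma A(e_i,v).
\end{aligned}
\end{equation}
Therefore
\begin{align*}
(\nabla_2\gamma+\gamma\nabla_1\gamma)e_1&=A_{11}+A_{22}=0,\\
(\nabla_1\cJ+\cJ\nabla_2\cJ)e_1&=-\gamma(A_{11}+A_{22})=0.
\end{align*}
The operator in the first line is multiplication by a quaternion, and the one in the second line commutes with $\HH$. Both kill $e_1$, so both vanish:
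\begin{equation}\label{eqn:holo}
\nabla_2\gamma=-\gamma\nabla_1\gamma,\qquad \nabla_1\cJ+\cJ\nabla_2\cJ=0.
\end{equation}

The first equation says that $\gamma$ is a holomorphic map to $S^2$, suitably oriented. So if $\gamma$ is non-constant, then $\nabla_1\gamma\neq0$ outside a finite set. The second equation says that $D(\cJ X)=\cJ\,DX$, so that $D$ is complex linear.

We can now produce solutions of $DX=0$.

\begin{lemma}\label{lem:kernel}
We have $\dim_\R\ker D\geq 2(e-b)$. In case (A), if $\gamma$ is non-constant, then $\dim_\R\ker D\geq 2(e-b)+8$.
\end{lemma}

\begin{proof}
The bundle $(E,\cJ)$ has complex rank two. By Riemann--Roch and \eqref{eqn:degE},
\[
\dim_\R\ker D-\dim_\R\mathrm{coker}\,D=2\big(\deg(E,\cJ)+\chi(S)\big)=2(e-b).
\]
This proves the first claim.

In case (A), for each constant $q\in\HH$ the form $q\,dF$ is smooth on $S$. It has type $(0,1)$, because $qe_2=-\cJ qe_1$. By \eqref{eqn:div} and the first variation formula,
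\[
\int\ip{DX}{q\,dF}=2\int\Div(\bar qX)=0\qquad\text{for all } X\in\Gamma(E).
\]
The image of $D$ is invariant under $\cJ$, so it is also orthogonal to $\cJ q\,dF=-q\gamma\,dF$. Thus all the forms $(q_0+q_1\gamma)\,dF$, with $q_0,q_1\in\HH$, are orthogonal to the image of $D$. If $\gamma$ is non-constant, such a form vanishes identically only when $q_0=q_1=0$. Hence $\dim_\R\mathrm{coker}\,D\geq8$.
\end{proof}

The next lemma handles the case of equality in the stability inequality.

\begin{lemma}\label{lem:jacobi}
If $DX=0$, then on $S^\circ$ we have
\begin{equation}\label{eqn:jacobi}
L(X^\perp)=2\gamma\,(\nabla_1\gamma)\,(\nabla_1X)^\top.
\end{equation}
Consequently, if $\gamma$ is non-constant, $DX=0$, and $(I_\alpha X)^\perp$ is a Jacobi field for $\alpha=0,1,2,3$, then $X$ is parallel.
\end{lemma}

\begin{proof}
Again write $Y_i=\nabla_iX$. Polarize \eqref{eqn:second-var} against a compactly supported normal section $s$. We have $\Div s=0$ and $\ip{\nabla_ks}{e_i}=-\ip{A_{ik}}{s}$, so an integration by parts gives
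\begin{equation}\label{eqn:L}
L(X^\perp)=-(\Delta X+\cR X)^\perp+2\sum_iA(e_i,Y_i^\top),
\end{equation}
where $\Delta=\mathrm{tr}\,\nabla^2$ is the Laplacian on $E$.

The equation $DX=0$ means that $Y_1=-\cJ Y_2$ and $Y_2=\cJ Y_1$. By \eqref{eqn:holo} we have $\nabla_2\cJ=\cJ\nabla_1\cJ$, and $\nabla_1\cJ$ anticommutes with $\cJ$. Computing in a frame which is parallel at the point under consideration,
\begin{align*}
\Delta X&=-\nabla_1(\cJ Y_2)+\nabla_2(\cJ Y_1)\\
&=2\cJ(\nabla_1\cJ)Y_1-\cJ R(e_1,e_2)X.
\end{align*}
The curvature commutes with $\gamma$, while $e_2=\gamma e_1$ and $e_1=-\gamma e_2$. So the first Bianchi identity gives
\[
R(e_1,e_2)X=-R(X,e_1)e_2+R(X,e_2)e_1=-\gamma\,\cR X.
\]
Since $\cJ=\gamma$ on $N$, the curvature terms in $(\Delta X+\cR X)^\perp$ cancel. Put $y=Y_1^\top$. By \eqref{eqn:nabla},
\[
-(\Delta X+\cR X)^\perp=-2\gamma(\nabla_1\cJ)y=2\gamma A(e_1,\gamma y)-2A(e_1,y).
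\]

Next, $Y_2^\top=-\gamma y$, and minimality gives $A(\gamma e_1,\gamma y)=-A(e_1,y)$. So the last term of \eqref{eqn:L} is $4A(e_1,y)$. Adding up, and using \eqref{eqn:nabla} once more,
\[
L(X^\perp)=2\gamma A(e_1,\gamma y)+2A(e_1,y)=2\gamma(\nabla_1\gamma)y.
\]
This is \eqref{eqn:jacobi}.

For the last assertion, apply \eqref{eqn:jacobi} to each $I_\alpha X\in\ker D$. Wherever $\nabla_1\gamma\neq0$ we get $(I_\alpha Y_1)^\top=0$ for all $\alpha$. Then $Y_1=0$ by \eqref{eqn:frame}, and $Y_2=\cJ Y_1=0$. Such points are dense, so $\nabla X\equiv0$.
\end{proof}

Parallel sections of $E$ lie in $\ker D$. If there is a nonzero one, its quaternionic multiples give a parallel frame. So the space of parallel sections has real dimension $4p(F)$, where $p(F)=1$ in case (B). The last lemma bounds the rest of the kernel by the index.

\begin{lemma}\label{lem:count}
If $\gamma$ is non-constant, then
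\[
\dim_\R\ker D\leq 4\,\Ind(F)+4p(F).
\]
\end{lemma}

\begin{proof}
Fix a smooth conformal metric on $S$. Let $s_1,\dotsc,s_m$, with $m=\Ind(F)$, be a basis for the sum of the negative eigenspaces of $Q$. Let $\cK_0$ be the space of $X\in\ker D$ such that $(I_\alpha X)^\perp$ is $L^2$-orthogonal to $s_l$ for all $\alpha$ and $l$. These are $4m$ real linear conditions, so
\[
\dim_\R\cK_0\geq\dim_\R\ker D-4m.
\]

Let $X\in\cK_0$. Each of the four numbers $Q((I_\alpha X)^\perp)$ is nonnegative, and by Lemma \ref{lem:trace} their sum is zero. So each one vanishes. A section which is orthogonal to the negative eigenspaces and has $Q=0$ is a Jacobi field. By Lemma \ref{lem:jacobi}, $X$ is parallel. Hence $\dim_\R\cK_0\leq4p(F)$.
\end{proof}

The theorems follow by comparing Lemmas \ref{lem:kernel} and \ref{lem:count}.

\begin{proof}[Proof of Theorem \ref{thm:index}]
Suppose that $\Sigma$ is oriented and $F$ is not holomorphic. Take $S=\Sigma$. Then $\gamma$ is non-constant, and
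\[
2(e-b)+8\leq\dim_\R\ker D\leq4\,\Ind(F)+4p(F),
\]
which is \eqref{eqn:index-or}.

Now suppose that $\Sigma$ is non-orientable. Let $S$ be its oriented double cover, with deck transformation $\tau$. On $S$ the normal Euler number is $2e$ and the branching order is $2b$. Since $\tau$ reverses orientation, $\gamma\circ\tau=-\gamma$. In particular $\gamma$ is non-constant, and Lemma \ref{lem:kernel} gives
\[
\dim_\R\ker D\geq4(e-b)+8.
\]

By \eqref{eqn:div}, the equation $DX=0$ does not depend on the orientation. So $\ker D=\cK^+\oplus\cK^-$ splits into sections which are even and odd under $\tau$. The endomorphism $\cJ$ is odd and preserves $\ker D$, so it maps $\cK^+$ isomorphically onto $\cK^-$. Therefore
\[
\dim_\R\cK^+\geq2(e-b)+4.
\]

The elements of $\cK^+$ are sections of $F^*TM$ over $\Sigma$, and $\cK^+$ is invariant under $\HH$. We may thus repeat the proof of Lemma \ref{lem:count} with $\cK^+$ in place of $\ker D$, using the negative eigenspaces of $Q$ on $\Sigma$, and applying Lemmas \ref{lem:trace} and \ref{lem:jacobi} on $S$. This gives $\dim_\R\cK^+\leq4\,\Ind(F)+4p(F)$, and \eqref{eqn:index-nonor} follows.
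\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Assume that $F$ is not holomorphic. Since $b=0$, $\Ind(F)=0$ and $e\geq-2$, Lemmas \ref{lem:kernel} and \ref{lem:count} give
\[
4\leq2e+8\leq\dim_\R\ker D\leq4p(F)\leq4.
\]
So $e=-2$, the holonomy of $F^*TM$ is trivial, and $\ker D$ is exactly the space of parallel sections.

As $\cJ$ preserves $\ker D$, it takes parallel sections to parallel sections, and so $\cJ$ is parallel. Then $(E,\cJ)$ is a trivial complex bundle, and \eqref{eqn:degE} gives $\chi(\Sigma)=e=-2$. Thus $\Sigma$ has genus two. Finally, the normal parts of the parallel sections span $N$, and they are Jacobi fields by \eqref{eqn:jacobi}. So $F$ is not strictly stable, and (ii) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:R4}]
A reflection of $\R^4$ changes the sign of $e$, and preserves the hypotheses and all other terms in \eqref{eqn:R4}. So we may assume $e\geq0$. By Theorem \ref{thm:ends} we are in case (B), with $b=-(\Theta+r)$ and $p(F)=1$. The Gauss map is non-constant because $F$ is not holomorphic. Lemmas \ref{lem:kernel} and \ref{lem:count} now give
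\[
2(e+\Theta+r)\leq\dim_\R\ker D\leq4\,\Ind(F)+4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:K3}]
The metric is hyperk\"ahler; let $\omega_1,\omega_2,\omega_3$ be its K\"ahler forms. Let $\Sigma$ be one of the surfaces in question. It has $e=\beta\cdot\beta\geq0$, so by Theorem \ref{thm:stable} it is holomorphic for some $I=y_1I_1+y_2I_2+y_3I_3$. It is area-minimizing by Wirtinger's inequality, and its genus is given by the adjunction formula.

Moreover $\int_\beta\omega_\alpha=y_\alpha\,\mathrm{Area}(\Sigma)$ for $\alpha=1,2,3$. Hence $\beta\neq0$, and $\beta$ determines $I$. Since $H^1(M,\mathcal O)=0$, homologous divisors on $(M,I)$ are linearly equivalent. If $\beta\cdot\beta>0$, then $(M,I)$ carries a line bundle of positive square, and so is projective \cite[Chapter IV]{bhpv}. Its curves are then algebraic by Chow's theorem.
\end{proof}

\end{document}
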